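\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\vt}{\vartheta}

\begin{document}

\title[Born's problem for finite crystals]{Born's Problem for Finite Crystals and the Cubic Shape of Rock Salt}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a configuration $\sigma:\Z^3\to\{-1,0,1\}$ with $N$ ions, let
$H(\sigma)=\frac12\sum_{x\ne y}\sigma(x)\sigma(y)/|x-y|$ be its Coulomb energy, and let
$\chi(x)=(-1)^{x_1+x_2+x_3}$ be the rock-salt pattern. We prove that on every finite box filled with ions, the only minimizers of $H$ are $\pm\chi$. This settles for boxes the question of Born (1921) in its original finite form, which was known for periodic charges. We then let the ions choose their sites as well. For every $n\ge1$,
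\[
 \operatorname*{arg\,min}_{\sigma\text{ with }n^3\text{ ions}}H(\sigma)
 =\{\pm\chi\one_Q:\ Q\text{ is an }n\times n\times n\text{ cube}\}.
\]
For general $N$ we determine the minimal energy up to $O(N^{1/3})$, and show that every minimizer agrees with a rock-salt cube except at $O(N^{5/6})$ sites.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Statement of the main results}

A \emph{configuration} is a finitely supported function $\sigma:\Z^3\to\{-1,0,1\}$. The points of its support are the \emph{ions}, and $N$ denotes their number. The Coulomb energy and the rock-salt pattern are
\[
 H(\sigma)=\frac12\sum_{x\ne y}\frac{\sigma(x)\sigma(y)}{|x-y|},\qquad
 \chi(x)=(-1)^{x_1+x_2+x_3}.
\]
A \emph{box} is a product of intervals of integers, and a \emph{cube} is a box with equal sides.

In 1921 Born \cite{Born} asked how a finite piece of the cubic lattice should be filled with equally many positive and negative charges of the same magnitude so that $H$ is as small as possible. He conjectured that the answer is $\chi$; see \cite{BGMWZ,BK} for the history. B\'etermin and Kn\"upfer proved the periodic version.

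\begin{thmA}[B\'etermin and Kn\"upfer \cite{BK}]
Among periodic neutral charge distributions on $\Z^3$ with mean square one, the Coulomb energy per site, defined with a Gaussian convergence factor, is minimized exactly by $\pm\chi$.
\end{thmA}

The minimum is $-M/2$, where $M=1.7475645\ldots$ is Madelung's constant \cite{Mad,BGMWZ}. Theorem A is proved by Fourier analysis on a torus, in the tradition of Luttinger and Tisza \cite{LT}. Periodic Coulomb lattice gases can also be studied by reflection positivity \cite{FILS}.

Theorem A holds for every completely monotone function of the squared distance. The finite problem has no such universality. For the interaction $q^{|x-y|^2}$ on four consecutive sites, the energy of $+-+-$ minus that of $+--+$ is $2q(2q^3-q^8-1)$, which is positive for $q<1$ close to $1$. To our knowledge, Born's question has remained open for finite boxes. Our first result answers it, with an energy gap.

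\begin{theorem}[Born's problem for a box]\label{thm:box}
Let $B\subset\Z^3$ be a box and let $\sigma$ have support $B$. If $w$ is the number of nearest-neighbor pairs in $B$ with equal charges, then
\[
 H(\sigma)\ge H(\chi\one_B)+\frac{w}{40}.
\]
In particular, $\pm\chi\one_B$ are the only minimizers.
\end{theorem}

Neutrality is not assumed. When $|B|$ is even, the minimizers are neutral.

One may also prescribe only the number of ions and ask for the optimal shape. Born and Stern \cite{BS} computed electrostatic surface energies of rock salt in order to explain its cubic habit. Cuboids are also the accepted explanation of the magic numbers in mass spectra of alkali halide clusters \cite{Camp,Martin}. For nearest-neighbor interactions the answer is classical.

\begin{thmB}[see Alonso and Cerf \cite{AC}]
Among subsets of $\Z^3$ with $n^3$ points, the cubes have the largest number of nearest-neighbor pairs.
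\end{thmB}

Fluctuations around the cube in that model are studied in \cite{MPSS}. Friedrich and Kreutz \cite{FK} treat planar ionic systems with short-range forces. We prove the analogue of Theorem B for the full Coulomb interaction.

\begin{theorem}[Exact ground states]\label{thm:cube}
Let $n\ge1$. The minimizers of $H$ among all configurations with $n^3$ ions are exactly $\pm\chi\one_Q$, where $Q$ is a cube of side $n$.
\end{theorem}

Here the sites, the signs and the total charge are all free. For other values of $N$ we obtain the asymptotic shape. Put
\[
 \gamma=\sum_{\substack{k\in\Z^2\\ k_1,k_2\text{ odd}}}\frac1{2|k|\cosh^2(\pi|k|/2)}=0.0652\ldots,
\]
which is twice the classical surface energy per unit area of a cube face, and
\[
 D(\sigma)=\max\Big\{1,\ H(\sigma)+\frac M2N-3\gamma N^{2/3}\Big\}.
\]

\begin{theorem}[Surface energy and Wulff shape]\label{thm:wulff}
As $N\to\infty$,
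\[
 \min_{\sigma\text{ with }N\text{ ions}}H(\sigma)=-\frac M2N+3\gamma N^{2/3}+O(N^{1/3}).
\]
There is an absolute constant $C$ such that every configuration differs from $\chi\one_Q$ or $-\chi\one_Q$, for some cube $Q$, at no more than $CN^{2/3}D(\sigma)^{1/2}$ sites. For minimizers this number is $O(N^{5/6})$.
\end{theorem}

In all three theorems the ions are confined to $\Z^3$. We do not identify the exact minimizers when $N$ is not a cube.

\subsection{Outline of the proof and organization}

The method comes from the proof of the Mueller--Ho conjecture by Luo and Wei \cite[Lemma 5.1]{LW}. They expand a shifted theta function row by row using Poisson summation. Each one-dimensional factor is then split into its value at the half period and a remainder, which is bounded below by a squared cosine. We apply this splitting to operators, in all three coordinate directions at once. The result is an exact identity,
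\[
 \sqrt\pi\Big(H(\sigma)+\frac M2N\Big)
 =\sum_{\text{lines }\Pi}e(\Pi)+\sum_{\text{planes }\Pi}e(\Pi)+e(\Z^3),
\]
in which every term is nonnegative.

The squared-cosine bound shows that $e(\Pi)$ is at least a constant times the number of corners of the configuration in $\Pi$. A line or plane with more corners than an interval or a rectangle therefore costs extra energy. The last term can be smaller than its value for a perfect crystal, but only by a bounded amount, and three extra or defective lines essentially compensate for it. When the shape is free, an entropy inequality controls the number and the lengths of the occupied lines.

Summing over neutral lines and planes goes back to Madelung \cite{Mad}. Corner energies were introduced, for a different model, by Giuliani, Lebowitz and Lieb \cite{GLL}.

Section~\ref{sec:prelim} proves the identity. Sections~\ref{sec:box}, \ref{sec:cube} and \ref{sec:wulff} prove Theorems~\ref{thm:box}, \ref{thm:cube} and \ref{thm:wulff}. Appendix~\ref{app} evaluates the constants.

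\section{Preliminaries: theta estimates and decomposition of the energy}\label{sec:prelim}

In this section we split the energy into contributions of lines and planes. For $s>0$ put $q=e^{-s^2}$ and
\[
 \vt(s;t)=\sum_{j\in\Z}(-1)^jq^{j^2}\cos jt,\qquad \vt=\vt(s;0),\qquad
 c=\sum_{j\ge1}(-1)^{j-1}j^2q^{j^2}.
\]
Integrals without limits are taken over $0<s<\infty$ with respect to $ds$.

Let $G$ be convolution with $(-1)^jq^{j^2}$ on $\ell^2(\Z)$, and let $U=G-\vt I$. Write $\partial f(x)=f(x+1)-f(x)$. For $a\ge1$, define
\begin{equation}\label{eq:b}
 b_a=\langle\one_{[1,a]},U\one_{[1,a]}\rangle
 =2\sum_{j\ge1}(-1)^{j-1}\min\{j,a\}\,q^{j^2}.
\end{equation}

\begin{lemma}[One-dimensional estimates]\label{lem:theta}
We have $c>0$ and $U\ge c\,\partial^*\partial$. Moreover,
\begin{equation}\label{eq:order}
 2c\le b_2\le b_4\le\cdots\le b_5\le b_3\le b_1=1-\vt\le 2q,
\end{equation}
and
\begin{equation}\label{eq:diff}
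 |b_a-b_{a'}|\le2q^{(a+1)^2}\qquad(1\le a<a').
\end{equation}
\end{lemma}

\begin{proof}
Jacobi's product formula gives $\vt>0$ and
\[
 \vt(s;t)=\vt\prod_{j\ge1}\Big(1+\frac{2q^{2j-1}(1-\cos t)}{(1-q^{2j-1})^2}\Big)
 =\vt+\sum_{j\ge1}\alpha_j(1-\cos t)^j,\qquad\alpha_j>0.
\]
Differentiating twice at $t=0$ gives $\alpha_1=2c$. The symbols of $U$ and $\partial^*\partial$ are $\vt(s;t)-\vt$ and $2(1-\cos t)$. Hence $U\ge c\,\partial^*\partial$, and in particular $b_a\ge2c$.

By Parseval's identity,
\[
 b_a=\frac1{2\pi}\int_0^{2\pi}\sum_{j\ge0}\alpha_{j+1}(1-\cos t)^j(1-\cos at)\,dt=r_0-(-1)^ar_a,
\]
where $r_a=\sum_{j\ge0}\alpha_{j+1}2^{-j}\binom{2j}{j+a}$ is nonnegative and decreasing in $a$. This gives the ordering in \eqref{eq:order}. The last inequality there holds because the series for $1-\vt$ alternates.

Taking second differences in \eqref{eq:b}, we find
$r_a+2r_{a+1}+r_{a+2}=2q^{(a+1)^2}$. Since $|b_a-b_{a'}|\le r_a+r_{a+1}$, we obtain \eqref{eq:diff}.
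\end{proof}

From now on $f=\chi\sigma$, so that a rock-salt crystal corresponds to constant $f$. Lines and planes are always parallel to the coordinate axes, and we count only those that contain an ion. If $\Pi$ is a line, a plane or $\Z^3$, of dimension $k$, let $f_\Pi$ be the restriction of $f$ to $\Pi\cong\Z^k$ and put
\[
 e(\Pi)=\int\vt^{3-k}\langle f_\Pi,U^{\otimes k}f_\Pi\rangle,\qquad
 \lambda_k=\int\vt^{3-k}c^k.
\]

\begin{proposition}[Decomposition]\label{prop:dec}
For every configuration,
\begin{equation}\label{eq:dec}
 \sqrt\pi\Big(H(\sigma)+\frac M2N\Big)=\sum_{\text{lines}}e(\Pi)+\sum_{\text{planes}}e(\Pi)+e(\Z^3),
\end{equation}
and
\begin{equation}\label{eq:corner}
 e(\Pi)\ge\lambda_k\|\partial^{\otimes k}f_\Pi\|^2.
\end{equation}
\end{proposition}

\begin{proof}
Since $1/r=\frac2{\sqrt\pi}\int q^{r^2}$, we have
\[
 \sqrt\pi\,H(\sigma)=\int\big(\langle f,G^{\otimes3}f\rangle-N\big).
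\]
Expand $G^{\otimes3}=(\vt I+U)^{\otimes3}$. The terms with one factor $U$ act on each line separately, and those with two factors act on each plane separately. The remaining scalar term contributes $N\int(\vt^3-1)=-\sqrt\pi MN/2$, by the standard integral for Madelung's constant \cite{BGMWZ}. This proves \eqref{eq:dec}.

Inequalities between nonnegative operators are preserved by tensor products. Thus \eqref{eq:corner} follows from Lemma~\ref{lem:theta}.
\end{proof}

We call $\Pi$ \emph{regular} if $\pm f_\Pi$ is the indicator function of a box in $\Pi$. In that case $e(\Pi)$ is one of
\[
 L_a=\int\vt^2b_a,\qquad P_{a,a'}=\int\vt\,b_ab_{a'},\qquad K_{a,a',a''}=\int b_ab_{a'}b_{a''},
\]
where the indices are the side lengths. These numbers inherit the ordering \eqref{eq:order} in each index. In particular, over indices $\ge2$ they are smallest at $2$ and largest at $3$.

\begin{lemma}[Counting corners]\label{lem:corner}
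If $\Pi$ is not regular, then $\|\partial^{\otimes k}f_\Pi\|^2$ is at least $4$, $6$, $12$ for $k=1,2,3$, respectively.
\end{lemma}

\begin{proof}
We argue by induction for all nonzero, finitely supported, integer-valued functions $g$ on $\Z^k$. The indicator of a box has $\|\partial^{\otimes k}g\|^2=2^k$.

If $k=1$, the entries of $\partial g$ sum to zero, so $\|\partial g\|^2$ is even. It equals $2$ only if $\pm g$ is the indicator of an interval.

If $k>1$, slice $\partial_kg$ perpendicular to the last coordinate. The slices sum to zero, so at least two are nonzero, and each nonzero slice contributes at least $2^{k-1}$. Three of them give at least $3\cdot2^{k-1}$. If there are exactly two, then $g=g'\otimes\one_I$ for an interval $I$, and $\|\partial^{\otimes k}g\|^2=2\|\partial^{\otimes(k-1)}g'\|^2$. The induction hypothesis applies to $g'$.
\end{proof}

All the numerical information that we need is in the next lemma, which is proved in Appendix~\ref{app}.

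\begin{lemma}[Constants]\label{lem:const}
We have
\begin{gather*}
 \lambda_1>0.0564,\qquad\lambda_2>0.0158,\qquad\lambda_3>0.011,\qquad
 \textstyle\int c>0.217,\qquad\int b_3<1.028,\\
 0.1156<L_2\le L_3<0.1157,\qquad0.0765<P_{2,2}\le P_{3,3}<0.078,\qquad P_{1,1}<0.097,\\
 0.21<K_{2,2,2}<0.221,\qquad K_{3,3,3}<0.52,\qquad K_{1,1,1}<1.
\end{gather*}
Moreover, $L_a=\sqrt\pi\gamma+O(e^{-\pi a})$, and
\begin{equation}\label{eq:tail}
 8j^2\int\vt\,q^{j^2}<0.0085\qquad(j\ge3).
\end{equation}
\end{lemma}

Whether or not $\Z^3$ is regular, it follows that every nonzero configuration satisfies
\begin{equation}\label{eq:e3}
 e(\Z^3)\ge\min\{K_{2,2,2},12\lambda_3\}>0.132.
\end{equation}

\section{Comparison with the alternating box}\label{sec:box}

In this section the support is a fixed box $B$, and we compare $\sigma$ with $\chi\one_B$ term by term in \eqref{eq:dec}.

\begin{proof}[Proof of Theorem~\ref{thm:box}]
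The number $w$ counts the edges of $B$ across which $f$ changes sign. We may assume $w\ge1$. Let $k$ be the number of sides of $B$ of length at least $2$. Then $f$ is nonconstant on some $k$-dimensional unit cube in $B$. The graph of that cube is $k$-edge-connected, so $w\ge k$.

Put $E=\sqrt\pi\big(H(\sigma)-H(\chi\one_B)\big)$. Lines and planes on which $f$ is constant do not contribute to $E$. A line with $v\ge1$ sign changes has $\|\partial f_\Pi\|^2=2+4v$. Since $L_3\ge2\lambda_1$, it contributes at least
\[
 (2+4v)\lambda_1-L_3\ge v(6\lambda_1-L_3)>0.222\,v.
\]
A nonconstant plane section with both sides at least $2$ contributes at least $6\lambda_2-P_{3,3}>0$.

\emph{Case $k=3$.} By \eqref{eq:e3} and $w\ge3$,
\[
 E\ge0.222\,w+0.132-K_{3,3,3}>0.222\,w-0.388>0.09\,w.
\]

\emph{Case $k=2$.} A line with $v\ge1$ sign changes is also a plane section of width one, for which $\|\partial^{\otimes2}f_\Pi\|^2=4+8v$. That plane contributes at least
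\[
 (4+8v)\lambda_2-P_{1,1}\ge v(12\lambda_2-P_{1,1})>0.092\,v.
\]
H\"older's inequality gives $K_{3,3,1}\le K_{3,3,3}^{2/3}K_{1,1,1}^{1/3}<0.647$. Since $w\ge2$,
\[
 E\ge0.314\,w+0.132-0.647>0.056\,w.
\]

\emph{Case $k=1$.} Here $B$ is an interval of some length $a\ge2$, and we use $G=\vt I+U$ in one variable only. This gives
\[
 E=\int\big(\langle f,Uf\rangle-b_a\big)\ge(2+4w)\int c-\int b_3
 \ge w\Big(6\int c-\int b_3\Big)>0.27\,w.
\]

In each case $E>0.056\,w>\sqrt\pi\,w/40$.
\end{proof}

\section{Comparison with the cube}\label{sec:cube}

In this section we prove Theorem~\ref{thm:cube}. Let $A$ be the support of $\sigma$, and put $n=N^{1/3}$. Let $\ell$ and $m$ be the numbers of lines and planes that meet $A$, and set
\[
 \Delta=\ell-3n^2,\qquad\varphi(t)=1-t+t\log t\ge0.
\]

The first lemma is a refinement of the Loomis--Whitney inequality \cite{LoWh}. Its proof is the usual entropy argument; compare Han \cite{Han}. It does not require $n$ to be an integer.

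\begin{lemma}[Lengths of lines]\label{lem:entropy}
If $a_\Pi=|A\cap\Pi|$, then
\[
 \sum_{\text{lines}}\varphi(a_\Pi/n)\le\Delta.
\]
Also $m\ge3n$. If $\Delta=0$ or $m=3n$, then $A$ is a product of three sets of size $n$.
\end{lemma}

\begin{proof}
Let $(\xi_1,\xi_2,\xi_3)$ be uniformly distributed on $A$, and let $S$ denote Shannon entropy. The chain rule gives
\[
 \frac1N\sum_{\text{lines}}a_\Pi\log a_\Pi=\sum_{i=1}^3S\big(\xi_i\mid\xi_j,\ j\ne i\big)\le S(\xi_1,\xi_2,\xi_3)=\log N,
\]
with equality only if the coordinates are independent. Together with $\sum a_\Pi=3N$, this is the first inequality. If $\Delta=0$, then $A$ is a product and every $a_\Pi$ equals $n$.

The set $A$ lies in the product of its three coordinate projections, whose sizes add up to $m$. The assertions about $m$ follow from the arithmetic-geometric mean inequality.
\end{proof}

For the rest of the section $n\ge2$ is an integer and $Q$ is a cube of side $n$. Let $g_1$ and $g_2$ be the numbers of lines and planes that are not regular.

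\begin{lemma}[Energy comparison]\label{lem:compare}
We have
\begin{align*}
 \sqrt\pi\big(H(\sigma)-H(\chi\one_Q)\big)\ge{}&0.107\,(\Delta+g_1)+0.0765\,(m-3n)\\
 &+0.016\,g_2+e(\Z^3)-K_{n,n,n}.
\end{align*}
\end{lemma}

\begin{proof}
For the cube, the right side of \eqref{eq:dec} is $3n^2L_n+3nP_{n,n}+K_{n,n,n}$. By Lemmas~\ref{lem:corner} and \ref{lem:const}, a line that is not regular has
\[
 e(\Pi)\ge4\lambda_1>L_n+0.107,
\]
and a plane that is not regular has
\[
 e(\Pi)\ge6\lambda_2>P_{n,n}+0.016.
\]

Put $\delta_a=(b_n-b_a)_+$. A regular line of length $a$ has energy at least $L_n-\int\vt^2\delta_a$. By \eqref{eq:order}, a regular plane with sides $a,a'$ has energy at least
\[
 P_{n,n}-\int\vt(1-\vt)(\delta_a+\delta_{a'}).
\]
Such a plane contains regular lines of lengths $a$ and $a'$, in its two directions. We charge the two errors to one line of each direction. Every line lies in two planes, so the total charge on a regular line of length $a$ is at most
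\[
 \int\big(\vt^2+2\vt(1-\vt)\big)\delta_a\le2\int\vt\,\delta_a.
\]

This vanishes if $a=1$ or $a=n$. Otherwise put $j=\min\{a,n\}+1\ge3$. By \eqref{eq:diff}, the charge is at most $4\int\vt q^{j^2}$. The function $\varphi$ is monotone on each side of $1$, and $\varphi(t)\ge(t-1)^2/(2\max\{1,t\})$. Hence $\varphi(a/n)\ge1/(2j^2)$. By \eqref{eq:tail}, the charge is at most $0.0085\,\varphi(a/n)$, and by Lemma~\ref{lem:entropy} all the charges add up to at most $0.0085\,\Delta$.

It remains to use $L_n-0.0085>0.107$ and $P_{n,n}>0.0765$.
\end{proof}

The next lemma describes the sets for which $\Delta$ is too small to compensate for $K_{n,n,n}$.

\begin{lemma}[Sets with few lines]\label{lem:few}
Let $n\ge3$, $m>3n$ and $\Delta\le2$. Then $\Delta=2$ and, after a permutation of the coordinates,
\[
 A=\big((X_1\times X_2\times X_3)\setminus\{x\}\big)\cup\{x'\},
\]
where $|X_i|=n$, $x\in X_1\times X_2\times X_3$, $(x_1',x_2')\in X_1\times X_2$ and $x_3'\notin X_3$.
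\end{lemma}

\begin{proof}
We may assume that $A$ has $h\ge n+1$ nonempty horizontal layers. Let the $j$th layer have $N_j$ points and meet $p_j$ horizontal lines. Then $p_j\ge2\sqrt{N_j}\ge2$. Put $\mu^2=\max_jN_j$. At least $\mu^2$ vertical lines meet $A$, so
\begin{equation}\label{eq:layers}
 \Delta\ge\mu^2+\sum_jp_j-3n^2
 =(\mu-n)^2\Big(1+\frac{2n}\mu\Big)+\sum_j\Big(p_j-\frac{2N_j}\mu\Big).
\end{equation}
Each summand on the right is nonnegative.

\emph{Step 1: $n-1<\mu\le n$.} If $\mu\le n-1$, the first term on the right of \eqref{eq:layers} exceeds $3$. Suppose that $\mu>n$. Since $1\le N_j\le\mu^2$,
\[
 \sum_j\Big(2\sqrt{N_j}-\frac{2N_j}\mu\Big)\ge\sum_j\frac{2(\mu^2-N_j)}{\mu(\mu+1)}
 >\frac{2\mu}{\mu+1}>\frac32.
\]
The largest layer has $p_j\ge2n+1$, which adds $(1-2\varepsilon)_+$, where $\varepsilon=\mu-n$. The first term in \eqref{eq:layers} increases with $\varepsilon$, and it is at least $2\varepsilon^2$ for $\varepsilon\le1/2$. These two contributions add up to at least $1/2$. Thus $\Delta>2$, a contradiction.

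We can now write $\mu^2=n^2-r$ with $0\le r\le2n-2$. Put $D_j=n^2-N_j\ge r$ and $d_j=p_j-2N_j/n$. Then $\Delta\ge\sum_jd_j-r$, and $N_j\le\lfloor p_j^2/4\rfloor$ gives
\begin{equation}\label{eq:three}
 \begin{cases}
 d_j\ge2D_j/n,&\text{if }p_j\ge2n,\\
 d_j=2D_j/n-1\ \text{ and }\ D_j\ge n,&\text{if }p_j=2n-1,\\
 d_j\ge2-2/n\ \text{ and }\ D_j\ge n,&\text{if }2\le p_j\le2n-2.
 \end{cases}
\end{equation}

\emph{Step 2: $r<n$.} Suppose that $r\ge n$. Then $h\ge n^3/(n^2-n)>n+1$, and every $d_j$ is at least $\min\{2r/n-1,\,2-2/n\}$. We have
\[
 (n+2)\Big(2-\frac2n\Big)>2n\ge r+2,\qquad
 (n+2)\Big(\frac{2r}n-1\Big)=r+2+(r-n)\Big(1+\frac4n\Big).
\]
Hence $\Delta\le2$ forces $r=n$, $h=n+2$ and $N_j=n^2-n$ for all $j$. This contradicts $\sum N_j=n^3$.

\emph{Step 3.} Call a layer large if $D_j<n$, and let $k\ge1$ be the number of large layers. By \eqref{eq:three}, they have $p_j\ge2n$ and $d_j\ge2r/n$. The other layers have $d_j\ge1$, with equality only if $N_j=n^2-n$.

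If $k\ge n+1$, then \eqref{eq:layers} gives $\Delta\ge2n-r>2$. So $k\le n$, and
\[
 \Delta\ge\frac{r(2k-n)}n+n+1-k.
\]
If $2k<n$, the right side is at least $2+k(1-2/n)>2$. Hence $2k\ge n$, and then $k\ge n-1$. If $k=n-1$, equality holds throughout. There are then $n-1$ layers of size $n^2$ and two of size $n^2-n$, which again contradicts $\sum N_j=n^3$.

Thus $k=n$. By \eqref{eq:layers}, the numbers $p_j$ of the remaining layers add up to at most $r+2$. These layers therefore contain at most $(r+2)^2/4$ points. They also contain at least $nr$ points. For $r\ge1$ we have
\[
 nr\ge r\max\{3,r+1\}>(r+2)^2/4.
\]
So $r=0$, and the remaining layers consist of one point $x'$.

Equality now holds in \eqref{eq:layers}. Exactly $n^2$ vertical lines meet $A$, and each large layer has $p_j=2n$. A layer with $n^2$ points is then a product $X_1\times X_2$ of two sets of size $n$, and it equals the vertical projection of $A$. The large layers contain $n^3-1$ points in total, which gives the stated form.
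\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
The case $n=1$ is trivial. If $A$ is a cube, we apply Theorem~\ref{thm:box}. Otherwise we show that the right side in Lemma~\ref{lem:compare} is positive. Recall \eqref{eq:e3} and the bound $K_{n,n,n}\le K_{3,3,3}<0.52$.

If $m=3n$, then $A$ is a product in which some factor is not an interval. Hence $g_1\ge n^2\ge4$, and
\[
 4\cdot0.107+0.132>0.52.
\]
From now on let $m\ge3n+1$. Then $\Delta\ge1$ by Lemma~\ref{lem:entropy}. If $n=2$, it suffices to note that
\[
 0.107+0.0765+0.132>K_{2,2,2}.
\]
If $n\ge3$ and $\Delta+g_1\ge3$, we use
\[
 3\cdot0.107+0.0765+0.132=0.5295>0.52.
\]

In the remaining case, $A$ has the form given in Lemma~\ref{lem:few}, with $\Delta=2$ and $g_1=0$. Since all lines are regular, the product is a cube, which we may take to be $Q$. For the same reason, $x$ is a vertex of $Q$, the point $x'$ is adjacent to a point $x''\in Q\setminus\{x\}$, and
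\[
 \pm f=\one_Q-\one_{\{x\}}+\one_{\{x'\}}.
\]
The three planes through $x$ are not regular, so $g_2\ge3$.

Put $T=(\partial^*\partial)^{\otimes3}$. Each of the three indicator functions $g$ above has $\langle g,Tg\rangle=8$, and $T\one_Q(x)=1$. Thus
\[
 \|\partial^{\otimes3}f\|^2=22+2\big(T\one_Q(x')-T\one_{\{x\}}(x')\big).
\]
Here $T\one_Q(x')=-1$ if $x''$ is a vertex of $Q$, and it is zero otherwise. Also $T\one_{\{x\}}(x')=2$ if $x''$ is a horizontal neighbor of $x$, and it is nonpositive otherwise. These two cases exclude each other, because $n\ge3$. Hence $\|\partial^{\otimes3}f\|^2\ge18$, and \eqref{eq:corner} gives $e(\Z^3)>0.198$. Finally,
\[
 2\cdot0.107+0.0765+3\cdot0.016+0.198=0.5365>0.52.\qedhere
\]
\end{proof}

\section{Comparison for an arbitrary number of ions}\label{sec:wulff}

In this section $n=N^{1/3}$ is real, $L_\infty=\sqrt\pi\gamma$, and $C$ denotes absolute constants. Let $\operatorname{Per}(A)$ be the number of nearest-neighbor pairs with exactly one point in $A$.

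We use the quantitative Wulff inequality of Figalli, Maggi and Pratelli \cite{FMP}. Applied to a union of unit cubes, with the cube as Wulff shape, it gives the following statement. For every finite nonempty $A\subset\Z^3$ we have $\operatorname{Per}(A)\ge6|A|^{2/3}$, and there is a cube $Q\subset\Z^3$ with
\begin{equation}\label{eq:fmp}
 |A\triangle Q|\le C|A|^{2/3}\big(1+\operatorname{Per}(A)-6|A|^{2/3}\big)^{1/2}.
\end{equation}
The term $1$ accounts for rounding the cube to the lattice.

\begin{proof}[Proof of Theorem~\ref{thm:wulff}]
\emph{Upper bound.} Put $n_0=\lfloor n\rfloor$. Fill $h=\lfloor N/n_0^2\rfloor\ge n_0$ layers of size $n_0\times n_0$, and place the remaining ions row by row in one more layer. Take $f=1$ on this set. All lines are regular, and
\[
 \ell\le n_0^2+2n_0(h+1)=3n^2+O(n).
\]
All but $O(n)$ lines have length at least $n_0$. So the lines contribute at most $3n^2L_\infty+O(n)$ to \eqref{eq:dec}.

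The set is a disjoint union of at most three boxes, and the forms $e(\Pi)$ are positive semidefinite. Hence each of the $O(n)$ planes contributes at most $9P_{1,1}$, and $e(\Z^3)\le9K_{1,1,1}$. This proves the upper bound for the minimum.

\emph{Lower bound.} For a line put $v_\Pi=\|\partial f_\Pi\|^2-2$. If the line is not regular, then $v_\Pi\ge2$ and
\[
 e(\Pi)\ge(2+v_\Pi)\lambda_1\ge L_\infty+0.05\,v_\Pi.
\]
A regular line of length $a\le n/2$ has
\[
 L_a\ge L_\infty-10^{-4}\ge L_\infty-10^{-3}\varphi(a/n),
\]
because $\varphi(1/2)>0.15$. There are at most $6n^2$ lines with more than $n/2$ ions, and those that are regular have $L_a\ge L_\infty-Ce^{-\pi n/2}$. We discard the other terms in \eqref{eq:dec} and apply Lemma~\ref{lem:entropy}. This gives
\[
 \sqrt\pi\Big(H(\sigma)+\frac M2N-3\gamma N^{2/3}\Big)\ge0.11\,\Delta+0.05\sum_{\text{lines}}v_\Pi-C,
\]
which proves the lower bound for the minimum.

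\emph{Shape.} Let $A_\pm=\{f=\pm1\}$ and $N_\pm=|A_\pm|$. We may assume $N_+\ge N_-$. With $D=D(\sigma)$, the last estimate gives
\[
 \operatorname{Per}(A_+)+\operatorname{Per}(A_-)\le\sum_{\text{lines}}\|\partial f_\Pi\|^2
 =6N^{2/3}+2\Delta+\sum_{\text{lines}}v_\Pi\le6N^{2/3}+CD.
\]
The left side is at least $6N_+^{2/3}+6N_-^{2/3}$, and $N^{2/3}-N_+^{2/3}\le\frac23N_-^{2/3}$. Hence $N_-^{2/3}\le CD$. It follows that
\[
 N_-\le CN^{2/3}D^{1/2},\qquad\operatorname{Per}(A_+)\le6N_+^{2/3}+CD.
\]
Now apply \eqref{eq:fmp} to $A_+$. For minimizers, $D\le CN^{1/3}$.
\end{proof}

\appendix
\section{Series representations and finite-sum estimates}\label{app}

We prove Lemma~\ref{lem:const}. All the formulas come from the Poisson representation
\begin{equation}\label{eq:poisson}
 \vt(s;t)=\frac{\sqrt\pi}s\sum_{k\text{ odd}}e^{-(t+\pi k)^2/(4s^2)}.
\end{equation}

\subsection{Lines}
By \eqref{eq:poisson},
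\[
 \int\vt^2q^{j^2}=\sqrt\pi\sum_k\frac{\rho_k^{\,j}}{|k|},\qquad\rho_k=e^{-\pi|k|},
\]
where $k$ runs over the points of $\Z^2$ with both coordinates odd. Summing over $j$ gives
\[
 L_a=2\sqrt\pi\sum_k\frac{\rho_k\big(1-(-\rho_k)^a\big)}{|k|(1+\rho_k)^2},\qquad
 \lambda_1=\sqrt\pi\sum_k\frac{\rho_k(1-\rho_k)}{|k|(1+\rho_k)^3}.
\]
In particular, $L_a=\sqrt\pi\gamma+O(e^{-\pi a})$.

The four terms with $|k|^2=2$ have $\rho_k=0.01176198\ldots$. They contribute $0.115189\ldots$ to $L_2$, $0.115205\ldots$ to $L_3$, and $0.05626\ldots$ to $\lambda_1$. The eight terms with $|k|^2=10$ contribute $0.000434\ldots$ to each of $L_2,L_3$, and $0.00021\ldots$ to $\lambda_1$. The remaining terms are positive and add up to less than $10^{-5}$. This proves the bounds for $L_2$, $L_3$ and $\lambda_1$.

\subsection{Corner constants}
Put $u=\pi^2/(4s^2)$, so that $|ds|=\frac\pi4u^{-3/2}du$. Then \eqref{eq:poisson} and $2c=\partial_t^2\vt(s;0)$ give
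\[
 \vt=4\sqrt{\frac u\pi}\sum_{k\ge1\text{ odd}}e^{-k^2u},\qquad
 c=\frac4{\pi^2}\sqrt{\frac u\pi}\sum_{k\ge1\text{ odd}}u(2k^2u-1)e^{-k^2u}.
\]
For $u\ge1/2$ all terms are nonnegative. Keeping only this range and only $k=1$, we obtain
\begin{align*}
 \lambda_2&\ge\frac{16}{\pi^{9/2}}\int_{1/2}^\infty u^2(2u-1)^2e^{-3u}\,du
 =\frac{16e^{-3/2}}{\pi^{9/2}}\cdot\frac{62}{81}>0.0158,\\
 \lambda_3&\ge\frac{16}{\pi^{13/2}}\int_{1/2}^\infty u^3(2u-1)^3e^{-3u}\,du
 =\frac{16e^{-3/2}}{\pi^{13/2}}\cdot\frac{1282}{243}>0.011,\\
 \int c&\ge\frac1{\pi^{3/2}}\int_{1/2}^\infty(2u-1)e^{-u}\,du=\frac{2e^{-1/2}}{\pi^{3/2}}>0.217.
\end{align*}
Moreover, $b_3=3(1-\vt)-4q+2q^4$ and $\int(1-\vt)=\sqrt\pi\log2$. Hence
\[
 \int b_3=\sqrt\pi\Big(3\log2-\frac32\Big)<1.028.
\]

\subsection{Planes}
Let $\mathsf K_0$ be the modified Bessel function. By \eqref{eq:poisson},
\[
 I(j):=\int\vt\,q^j=2\sqrt\pi\sum_{k\ge1\text{ odd}}\mathsf K_0(\pi k\sqrt j).
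\]
Consecutive partial sums of the asymptotic series of $\mathsf K_0$ enclose its value \cite[\S10.40]{DLMF}. Its first term gives
\[
 I(j^2)\le\sqrt{\frac{2\pi}j}\,\frac{e^{-\pi j}}{1-e^{-2\pi j}}.
\]
Thus $I(9)<1.17\cdot10^{-4}$. The product of the right side and $j^2$ decreases for $j\ge3$, so \eqref{eq:tail} follows.

The first six terms of the asymptotic series give the following values. The error is at most $1$ in the first entry and at most $0.1$ in the others.
\[
\begin{array}{c|cccccccc}
 j&2&5&8&10&13&17&18&25\\\hline
 10^6I(j)/(2\sqrt\pi)&6818&413.7&57.4&19.0&4.4&0.8&0.6&0.0
\end{array}
\]
Put $R=q-2q^4+3q^9$. By \eqref{eq:b}, we have $2R-6q^{16}\le b_3\le2R$. Since $b_3\ge0$,
\[
 R^2-6q^{17}-18q^{25}\le\tfrac14b_3^2\le R^2=q^2-4q^5+4q^8+6q^{10}-12q^{13}+9q^{18}.
\]
The table now gives $0.077<P_{3,3}<0.078$. By \eqref{eq:order} and \eqref{eq:diff},
\[
 P_{2,2}\ge P_{3,3}-4I(9)>0.0765,\qquad P_{1,1}\le4I(2)<0.097.
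\]

\subsection{The last term}
Let $Q_n$ be a cube of side $n$. For $\chi\one_{Q_n}$, identity \eqref{eq:dec} reads
\[
 K_{n,n,n}=\sqrt\pi\Big(H(\chi\one_{Q_n})+\frac M2n^3\Big)-3n^2L_n-3nP_{n,n}.
\]
The energy is zero for $n=1$. For $n=2$ and $n=3$, we count pairs by expanding $(2-2q)^3$ and $(3-4q+2q^4)^3$. This gives
\begin{align*}
 H(\chi\one_{Q_2})&=-12+\frac{12}{\sqrt2}-\frac4{\sqrt3}=-5.82411\ldots,\\
 H(\chi\one_{Q_3})&=-\frac{97}2+\frac{81}{\sqrt2}-\frac{30}{\sqrt3}-\frac{72}{\sqrt5}+\frac{48}{\sqrt6}
 =-21.14832\ldots.
\end{align*}
The first term in the formula for $K_{n,n,n}$ therefore equals $1.5487\ldots$, $2.0669\ldots$ and $4.3315\ldots$ for $n=1,2,3$. The bounds already proved for $L_n$ and $P_{n,n}$ yield
\[
 K_{1,1,1}<0.973,\qquad0.21<K_{2,2,2}<0.221,\qquad K_{3,3,3}<0.518.
\]
This completes the proof of Lemma~\ref{lem:const}.\qed

\begin{thebibliography}{99}

\bibitem{AC} L. Alonso and R. Cerf, The three dimensional polyominoes of minimal area, \emph{Electron. J. Combin.} 3 (1996), R27.

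\bibitem{BK} L. B\'etermin and H. Kn\"upfer, On Born's conjecture about optimal distribution of charges for an infinite ionic crystal, \emph{J. Nonlinear Sci.} 28 (2018), 1629--1656; arXiv:1704.02887.

\bibitem{Born} M. Born, \"Uber elektrostatische Gitterpotentiale, \emph{Z. Phys.} 7 (1921), 124--140.

\bibitem{BS} M. Born and O. Stern, \"Uber die Oberfl\"achenenergie der Kristalle und ihren Einflu{\ss} auf die Kristallgestalt, \emph{Sitzungsber. Preuss. Akad. Wiss.} (1919), 901--913.

\bibitem{BGMWZ} J. M. Borwein, M. L. Glasser, R. C. McPhedran, J. G. Wan and I. J. Zucker, \emph{Lattice Sums Then and Now}, Cambridge University Press, 2013.

\bibitem{Camp} J. E. Campana et al., Effect of cluster surface energies on secondary-ion-intensity distributions from ionic crystals, \emph{Phys. Rev. Lett.} 47 (1981), 1046--1049.

\bibitem{FMP} A. Figalli, F. Maggi and A. Pratelli, A mass transportation approach to quantitative isoperimetric inequalities, \emph{Invent. Math.} 182 (2010), 167--211.

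\bibitem{FK} M. Friedrich and L. Kreutz, Finite crystallization and Wulff shape emergence for ionic compounds in the square lattice, \emph{Nonlinearity} 33 (2020), 1240--1296.

\bibitem{FILS} J. Fr\"ohlich, R. B. Israel, E. H. Lieb and B. Simon, Phase transitions and reflection positivity. II. Lattice systems with short-range and Coulomb interactions, \emph{J. Stat. Phys.} 22 (1980), 297--347.

\bibitem{GLL} A. Giuliani, J. L. Lebowitz and E. H. Lieb, Checkerboards, stripes, and corner energies in spin models with competing interactions, \emph{Phys. Rev. B} 84 (2011), 064205.

\bibitem{Han} T. S. Han, Nonnegative entropy measures of multivariate symmetric correlations, \emph{Inform. and Control} 36 (1978), 133--156.

\bibitem{LoWh} L. H. Loomis and H. Whitney, An inequality related to the isoperimetric inequality, \emph{Bull. Amer. Math. Soc.} 55 (1949), 961--962.

\bibitem{LW} S. Luo and J. Wei, A complete proof of Mueller--Ho conjecture, arXiv preprint, October 2026.

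\bibitem{LT} J. M. Luttinger and L. Tisza, Theory of dipole interaction in crystals, \emph{Phys. Rev.} 70 (1946), 954--964.

\bibitem{Mad} E. Madelung, Das elektrische Feld in Systemen von regelm\"a{\ss}ig angeordneten Punktladungen, \emph{Phys. Z.} 19 (1918), 524--533.

\bibitem{MPSS} E. Mainini, P. Piovano, B. Schmidt and U. Stefanelli, $N^{3/4}$ law in the cubic lattice, \emph{J. Stat. Phys.} 176 (2019), 1480--1499.

\bibitem{Martin} T. P. Martin, Alkali halide clusters and microcrystals, \emph{Phys. Rep.} 95 (1983), 167--199.

\bibitem{DLMF} F. W. J. Olver et al. (eds.), \emph{NIST Handbook of Mathematical Functions}, Cambridge University Press, 2010.

\end{thebibliography}

\end{document}
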